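\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\cdeg}{\mathop{\mathrm{cdeg}}}
\newcommand{\level}{\mathop{\mathrm{level}}}
\newcommand{\keel}{\mathop{\mathrm{keel}}}
\newcommand{\hgt}{\mathop{\mathrm{ht}}}
\newcommand{\Mor}{\mathrm{Mor}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}

\title{The Connecting Degree of a\\ Rationally Connected Variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The connecting degree of a polarized complex variety is the least degree of
an irreducible rational curve through two general points. We extend Schicho's
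level and keel from surfaces to all dimensions, and prove that they determine
the connecting degree up to a factor depending only on the dimension.
No assumption is made on the singularities. As consequences, we obtain
quantitative forms of the criteria for rational connectedness by twisted
pluriforms and by slopes of the tangent bundle. Along the way we prove a
linear height bound in the theorem of Graber, Harris and Starr.
\end{abstract}

\section*{Introduction}

The connecting degree $\cdeg(H)$ of a polarized variety $(X,H)$ is the least
degree of an irreducible rational curve through two general points. It is
finite exactly when $X$ is rationally connected, and it bounds from below the
degree of every parametrization of $X$, proper or not. The usual proofs of
rational connectedness produce a chain of curves and then attach further
curves until it can be smoothed. The number of these further curves depends
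on $X$ in an uncontrolled way.

For rational surfaces, Schicho \cite{Sch} showed that two invariants of
adjoint linear systems, the level and the keel, determine the least degree of
a proper parametrization up to a factor of~$2$. Over $\CC$, the same bounds
hold for the connecting degree. The statement on parametrizations fails for
fourfolds (Example~\ref{ex:hpt}). We prove that the statement on connecting
curves holds in every dimension $n$: for every nef and big $H$,
\[ (n+1)\level(H)+\keel(H)\ \le\ \cdeg(H)\ \le\
   c_n\,\bigl(\level(H)+\keel(H)\bigr), \]
where $c_n$ depends only on $n$ (Theorem~\ref{thm:main}).

This has consequences in which level and keel do not appear
(Corollaries \ref{cor:forms}--\ref{cor:fano}). Up to a factor depending
on $n$, the connecting degree is the supremum of the ratios $p/q$ for which
$\Omega_X^{\otimes p}(qH)$ has a nonzero section. If $T_X$ has minimal slope
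$\mu>0$ with respect to a movable class $\alpha$, then
$\cdeg(H)\le 2c_n\,H\cdot\alpha/\mu$. This makes the criterion of
Bogomolov--McQuillan \cite{BM} and Campana--P\u{a}un \cite{CP} quantitative
for the full tangent bundle. On a klt K\"ahler--Einstein Fano variety, two
general points lie on an irreducible rational curve whose anticanonical
degree is bounded in terms of $n$ alone.

For curves through \emph{one} general point, the answer is classical: their
least degree lies between $2\level(H)$ and $2n\level(H)$, by
\cite{MM,BDPP}; see also \cite{Lub} for surfaces. For two points, Koll\'ar,
Miyaoka and Mori \cite{KMM2} gave a bound when $X$ is a Fano manifold and
$H=-K_X$. Recently, Jovinelly, Lehmann and Riedl \cite{JLR} recovered the
level from the dimensions of families of rational curves, and found very free
curves on all interior rational rays of the nef cone of curves of a Fano
manifold. Xu \cite{Xu} found very free curves in the smooth loci of klt Fano
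varieties. We know of no earlier estimate of the connecting degree with a
uniform constant for arbitrary polarized varieties of dimension at least three.

As in \cite{Sch}, the upper bound comes from an adjoint chain. Birkar's
boundedness theorems \cite{Bir1,Bir2} replace the classification of minimal
surfaces. The main new step is to lift a curve through one fibration of the
chain at a cost that is linear in a single intersection number
(Theorem~\ref{thm:lift}). We do not make $c_n$ explicit, and we leave open
whether level and keel control the degree of parametrizations of rational
threefolds.

\section{Connecting Degree}

We work over $\CC$. Divisors have rational coefficients, and $\sim$ denotes
$\QQ$-linear equivalence. Let $X$ be a smooth projective variety of dimension
$n\ge1$, and let $H$ be a nef and big divisor on $X$.

A rational curve $C$ is a nonconstant morphism $\PP^1\to X$. It is
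\emph{free} if $T_X|_C$ is nef, and \emph{very free} if $T_X|_C$ is ample.
We define $\cdeg(H)$ as the minimum of $H\cdot C$ over all very free curves,
and as $\infty$ if there are none.

The deformations of a very free curve join two general points. Conversely, if
an irreducible family of rational curves joins two general points, then its
general member is very free \cite[II.3, IV.3]{Kol}. Hence $\cdeg(H)$ does
not change when we pull $H$ back to a birational model, and for a singular
variety we may compute it on any resolution.

\begin{example} \label{ex:cone}
Let $X$ be the ruled surface $F_e$, $e\ge2$, with negative section $\sigma$
and fiber $F$, and let $H=\sigma+eF$. Any two points are joined by a chain of
degree at most $2$. But a very free curve has $\sigma\cdot C\ge0$ and
$F\cdot C\ge1$, and so $\cdeg(H)=e$. Bounds for chains therefore say little
about the connecting degree.
\end{example}

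\begin{example} \label{ex:hpt}
Hassett, Pirutka and Tschinkel \cite{HPT} found a smooth projective family of
rationally connected fourfolds in which the rational members are dense and the
very general member is irrational. Fix a relatively very ample $H$. The
connecting degree is bounded on the family, because very free curves deform to
nearby members. By Theorem~\ref{thm:lb} below, so are level and keel. The
members with a proper parametrization of degree at most $N$ form a
constructible set. It contains no nonempty open set, so it is not dense. Hence
the least degree of a proper parametrization is unbounded on the rational
members.
\end{example}

\section{Preliminaries}

This section collects known results. We often omit pullbacks from the
notation, and we use the following conventions.

\begin{itemize}
\item The boundary $\Delta$ of a pair $(X,\Delta)$ is effective. The pair is
  $\epsilon$-lc if all its log discrepancies are at least $\epsilon$. The
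  letter $\epsilon$ denotes a rational number in $(0,1)$. We write snc for
  simple normal crossing.
\item A contraction is a surjective projective morphism of normal varieties
  with connected fibers. For a morphism to $\PP^1$, the class of a fiber is $F$.
\item A free curve has nonnegative degree on pseudo-effective divisors. Its
  general deformation avoids any given closed set of codimension at least two,
  and is transversal to any given morphism from a smooth variety. This follows
  from the smoothness of the evaluation map \cite[II.3.5, II.3.7]{Kol}.
\item A minimal model of $(X,\Delta)$ over $Z$ is a birational map
  $X\dashrightarrow Y$ over $Z$ that extracts no divisor, such that $Y$ is
  $\QQ$-factorial, $K_Y+\Delta_Y$ is nef over $Z$, and on a common resolution
  $(K_X+\Delta)-(K_Y+\Delta_Y)$ is effective and exceptional over $Y$. Here
  $\Delta_Y$ is the pushforward. If $(X,\Delta)$ is $\epsilon$-lc, so is
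  $(Y,\Delta_Y)$.
\end{itemize}

\begin{theorem}[\cite{BCHM}] \label{thm:mmp}
Let $(X,\Delta)$ be a $\QQ$-factorial klt pair, projective over $Z$. Assume
that $\Delta$ is big and $K_X+\Delta$ is pseudo-effective over $Z$. Then there
is a minimal model $Y$ over $Z$, and $K_Y+\Delta_Y$ is semiample over $Z$.
The least $\theta\ge0$ for which $K_X+\theta\Delta$ is pseudo-effective over
$Z$ is rational.
\end{theorem}

\begin{theorem}[{\cite[Theorems 1.1 and 1.8]{Bir1}}] \label{thm:bab}
Given $f$ and $\epsilon$, there are positive integers $m,v$ and a rational
$\eta\in(0,1)$ with the following property. Let $(Y,\Delta)$ be a projective
$\epsilon$-lc pair of dimension $f$, with $-K_Y$ ample and $\Delta\sim-K_Y$.
Then $-mK_Y$ is a very ample Cartier divisor, $(-K_Y)^f\le v$, and
$(Y,\Delta+\eta D)$ is lc for every effective $D\sim-K_Y$.
\end{theorem}

Such a variety $Y$ is rationally connected \cite{Zha}.

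\begin{theorem} \label{thm:cbf}
Let $(Y,\Delta)$ be a projective $\epsilon$-lc pair of dimension $n$, and let
$Y\to Z_0$ be a contraction with $\dim Z_0>0$. Assume that $\Delta$ is big over
$Z_0$ and that $K_Y+\Delta\sim L_0$ for a $\QQ$-Cartier divisor $L_0$ on $Z_0$.
Let $Z\to Z_0$ be a resolution. Choose a resolution $X\to Y$ with a morphism
$\pi:X\to Z$, and write the pullback of $K_Y+\Delta$ as $K_X+\Gamma$. For a
prime divisor $P\subset Z$, let $t_P$ be the lc threshold of $\pi^*P$ with
respect to $(X,\Gamma)$ over the generic point of $P$. Put
$B_0=\sum(1-t_P)P$ and $M=L_0-K_Z-B_0$. \\
a) $M$ is nef whenever $Z$ dominates a suitable fixed model of $Z_0$
\cite[Theorem 0.2]{Amb}. \\
b) $t_P\ge\delta$ for a rational $\delta\in(0,1)$ depending only on $n$ and
$\epsilon$ \cite[Theorem 1.1]{Bir2}.
\end{theorem}

\begin{lemma} \label{lem:cone}
Let $(Y,\Delta)$ be a projective pair of dimension $n$, let $\phi:Y\to V$ be a
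morphism to a projective variety, and let $A$ be an ample Cartier divisor on
$V$. Assume that $K_Y+\Delta$ is $\phi$-nef and that the non-lc locus has finite
image in $V$. Then $K_Y+\Delta+2n\phi^*A$ is nef.
\end{lemma}

\begin{proof}
By the cone theorem for arbitrary pairs \cite[Theorem 1.1]{Fuj}, the closed
cone of curves is generated by classes on which $K_Y+\Delta$ is nonnegative,
classes coming from the non-lc locus, and curves $\Gamma$ with
$0<-(K_Y+\Delta)\cdot\Gamma\le2n$. Our hypotheses imply that the second kind is
contained in the first, and that $\phi^*A\cdot\Gamma\ge1$ for the third.
\end{proof}

\section{Level and Keel}

Let $\pi:X\dashrightarrow Z$ be a dominant rational map with $p=\dim Z\ge1$.
The pullbacks of rational $p$-forms on $Z$ span a saturated subsheaf of rank one
of $\Omega^p_X$. It is a line bundle, and we denote its class by $K_\pi$.
For the identity map we get $K_X$. If $g:X'\to X$ is a dominant morphism of
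smooth projective varieties, then
\begin{equation} \label{eq:pull}
K_{\pi\circ g}-g^*K_\pi \text{ is effective, and }
g_*K_{\pi\circ g}=K_\pi \text{ if $g$ is birational.}
\end{equation}
A \emph{quotient sum} is a finite formal sum $\Theta=\sum t_iK_{\pi_i}$, with
real $t_i\ge0$ and maps $\pi_i:X\dashrightarrow Z_i$ as above. Its
\emph{weight} is $w(\Theta)=\sum t_i(\dim Z_i+1)$. We define
\begin{align*}
\level(H)&=\sup\{\,t : H+tK_X \text{ is pseudo-effective}\,\},\\
\keel(H)&=\sup\{\,w(\Theta) : H+\level(H)K_X+\Theta
   \text{ is pseudo-effective}\,\}.
\end{align*}
If the level is infinite, we put $\keel(H)=0$. The level is the reciprocal of
the Fujita invariant. By \eqref{eq:pull}, both numbers are unchanged when $H$ is
pulled back to a birational model. So they are defined for singular varieties
as well.

\begin{example}
Let $X=(\PP^1)^n$, and let $H$ have multidegree $m_1\le\dots\le m_n$. Then
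$\level(H)=m_1/2$ and $\cdeg(H)=\sum m_i$. The projections to the factors give
$\keel(H)\ge\sum(m_i-m_1)$, and intersecting with the diagonal curve shows that
equality holds.
\end{example}

\begin{remark}
For a rational surface, these are the invariants of \cite{Sch}. There,
$H+\level(H)K_X\sim kP+E$, where $E$ is exceptional for a morphism to a
rational surface $S$. If $k=0$, a general very free curve on $S$ shows that our
keel is zero. If $k>0$, we may assume that $P$ is the fiber class of a
$\PP^1$-bundle $S\to\PP^1$. Intersecting with $P$ shows that only this fibration
can occur in $\Theta$. Its class is $-2P$ on $S$, so our keel is $k$.
\end{remark}

\section{The Lower Bound}

The argument is the one used in \cite{Sch}, with a very free curve in place of
the image of a line.

\begin{theorem} \label{thm:lb}
We have $\cdeg(H)\ge(n+1)\level(H)+\keel(H)$. If $X$ is not rationally
connected, then both sides are infinite.
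\end{theorem}

\begin{proof}
Let $C$ be a very free curve, and let $\pi:X\dashrightarrow Z$ be dominant with
$p=\dim Z\ge1$. After deforming $C$, the map $\pi$ defines a quotient bundle $Q$
of $T_X|_C$, of rank $p$ and degree $-K_\pi\cdot C$. It is ample. As $\pi$ does
not contract $C$, the map $T_{\PP^1}\to Q$ is nonzero, so one summand of $Q$ has
degree at least $2$. Hence $-K_\pi\cdot C\ge p+1$. Now intersect the
pseudo-effective classes in the definitions with $C$.

If $X$ is not rationally connected, then its maximal rationally connected
quotient $\pi:X\dashrightarrow Z$ has positive dimension and is not uniruled
\cite{GHS}. So $K_Z$ and $K_\pi$ are pseudo-effective \cite{BDPP}, and the level
or the keel is infinite.
\end{proof}

\section{The Adjoint Chain}

One step of the chain adds the canonical class to $H$ as long as the sum stays
pseudo-effective, and then passes to the base of the resulting fibration. The
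divisor induced on the base need not be nef. We therefore work with a larger
class of divisors.

An effective divisor $\Delta$ on a smooth variety $X$ is called
\emph{$\epsilon$-small} if $(X,\frac1{1-\epsilon}\Delta)$ is lc. For example, a
divisor with snc support and coefficients at most $1-\epsilon$ is
$\epsilon$-small. For a log resolution $p:X'\to X$ of $(X,\Delta)$, with reduced
exceptional divisor $\mathrm{Exc}(p)$, we put
\[ \Delta'=p_*^{-1}\Delta+(1-\epsilon)\,\mathrm{Exc}(p). \]
This divisor is again $\epsilon$-small, and it is big if $\Delta$ is.

\begin{lemma} \label{lem:small}
Let $\Delta$ be $\epsilon$-small. Then $(X,\Delta)$ is $\epsilon$-lc, so that
$K_{X'}+\Delta'-p^*(K_X+\Delta)$ is effective and exceptional. For every free
curve $C$ on $X'$,
\[ \epsilon\,p^*\Delta\cdot C\ \le\
   \Delta'\cdot C-(1-\epsilon)\,p^*(K_X+\Delta)\cdot C . \]
\end{lemma}

\begin{proof}
Write $\Delta=\epsilon\cdot0+(1-\epsilon)\cdot\frac1{1-\epsilon}\Delta$. Log
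discrepancies are affine in the boundary, and those of $(X,0)$ are at least $1$.
This gives the first claim. Since $(X,\frac1{1-\epsilon}\Delta)$ is lc,
\[ p^*\bigl((1-\epsilon)(K_X+\Delta)+\epsilon\Delta\bigr)
   \le(1-\epsilon)K_{X'}+\Delta' . \]
Intersect with $C$ and use $K_{X'}\cdot C<0$.
\end{proof}

Let $\pi:X\to Z$ be a contraction of smooth projective varieties. We call a
divisor $E$ on $X$ \emph{negligible} if two conditions hold. First, there is an
open set $Z^\circ\subset Z$, with complement of codimension at least two, over
which $E$ is effective and its support contains no fiber. Second, $E$ has
Iitaka dimension zero on a general fiber.

\begin{lemma} \label{lem:neg}
Assume that $(X,\Delta)$ is klt, $\Delta$ is big over $Z$, and
$K_X+\Delta\sim\pi^*L+E$ with $E$ negligible. Let $Y$ be a minimal model over
$Z$. Outside a subset of $Z$ of codimension at least two, $E_Y=0$, and
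$K_X+\Delta-E$ and $K_Y+\Delta_Y$ agree on a common resolution.
\end{lemma}

\begin{proof}
The divisor $E_Y$ is semiample over $Z$ and defines a contraction $Y\to Z_1$.
By the condition on the Iitaka dimension, $Z_1\to Z$ is birational. Shrink
$Z^\circ$ so that it is an isomorphism over $Z^\circ$. There $E_Y$ is effective
and relatively $\QQ$-linearly trivial, so it is the pullback of an effective
divisor $R$. On a common resolution, $E-E_Y$ equals the effective divisor
$(K_X+\Delta)-(K_Y+\Delta_Y)$. Hence $E\ge\pi^*R$ over $Z^\circ$, which forces
$R=0$. Both claims follow.
\end{proof}

The next lemma describes one step of the chain. The choice of models follows
Fujino and Mori \cite{FM}.

\begin{lemma} \label{lem:step}
Let $\Delta$ be big and $\epsilon$-small on $X$, and let $K_X+\Delta$ be
pseudo-effective but not big. Then there are a log resolution $p:X'\to X$ and a
contraction $\pi:X'\to Z$, with $Z$ smooth and $\dim Z<n$, such that
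\[ K_{X'}+\Delta'\sim\pi^*L+E \]
and the following hold. \\
a) $E$ is negligible and $p_*E$ is effective. \\
b) If $\dim Z>0$, then $L$ is big and $L\sim K_Z+B+M$. Here $M$ is nef, and $B$
is effective with snc support and coefficients at most $1-\delta$, where
$\delta=\delta(n,\epsilon)>0$.
\end{lemma}

\begin{proof}
Let $Y$ be a minimal model of $(X,\Delta)$. There is a contraction $Y\to Z_0$
with $K_Y+\Delta_Y\sim L_0$, where $L_0$ is ample on $Z_0$ and $\dim Z_0<n$. On
every log resolution $X'$ that dominates $Y$, we have
\[ K_{X'}+\Delta'=K_Y+\Delta_Y+E_0, \]
with $E_0$ effective and exceptional over $Y$. In particular, $E_0$ has Iitaka
dimension zero on a general fiber over $Z_0$. If $Z_0$ is a point, we are done.

Otherwise, choose such a resolution $X_1$ on which the boundary and $E_0$
together have snc support. Over some dense open $U\subset Z_0$, the morphism
$X_1\to Z_0$ is smooth and this support has relative normal crossings. Choose a
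resolution $Z\to Z_0$ that flattens $X_1\to Z_0$ and is high enough for
Theorem~\ref{thm:cbf}a. After shrinking $U$ and blowing up further, $Z\to Z_0$
is an isomorphism over $U$, and $Z\setminus U$ is an snc divisor. Let $X'$ be a
resolution of the main component of $X_1\times_{Z_0}Z$ which is an isomorphism
over $U$ and a log resolution of $(X,\Delta)$. By flatness, every prime divisor
of $X'$ whose image in $Z$ has codimension at least two is $p$-exceptional.

Let $R$ be the largest divisor on $Z$ such that $E_0-\pi^*R$ is effective over
all points of codimension one. It is effective and supported on $Z\setminus U$.
Put $E=E_0-\pi^*R$ and $L=L_0+R$. Then $L$ is big. Over each prime divisor of
$Z$ there is a prime divisor that dominates it and does not occur in $E$. So
$E$ is negligible. Its negative components are $p$-exceptional, which proves (a).

Apply Theorem~\ref{thm:cbf} to $Y\to Z_0$, with $\Gamma=\Delta'-E_0$, and put
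$B=B_0+R$. Then $L\sim K_Z+B+M$ with $M$ nef, and $B$ is supported on
$Z\setminus U$. The coefficient of $P$ in $B$ is $1-t'_P$, where $t'_P$ is the
lc threshold of $\pi^*P$ with respect to $(X',\Delta'-E)$ over the generic point
of $P$. Some divisor dominating $P$ has nonnegative coefficient in $\Delta'-E$,
so $t'_P\le1$.

Finally, let $Y'$ be a minimal model of $(X',\Delta')$ over $Z$, and let
$Y'\to Z_1$ be its relative semiample fibration. By Lemma~\ref{lem:neg}, $t'_P$
can be computed on the $\epsilon$-lc pair $(Y',\Delta'_{Y'})$.
Theorem~\ref{thm:cbf}b for $Y'\to Z_1$ gives $t'_P\ge\delta$.
\end{proof}

\section{Small Sections}

We need a form of the Graber--Harris--Starr theorem with a height bound. Let
$\mathbb{K}=\CC(t)$. The height $\hgt(x)$ of a $\mathbb{K}$-point of a
projective space is the degree of the corresponding map from $\PP^1$. We fix
projective embeddings of all quasi-projective varieties below. A morphism
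between such varieties multiplies heights by at most a constant, because it is
given by forms of bounded degree on the members of a finite open cover.

The proof combines a specialization argument in the spirit of \cite{GHMS} with
N\'eron's smoothening and the smoothing of combs from \cite{KMM1,GHS}.

\begin{theorem} \label{thm:sec}
Let $\mathcal Y\to T$ be a smooth projective morphism of quasi-projective
varieties, with rationally connected fibers of dimension $f\ge1$. There is a
constant $c$ with the following property. For every $\gamma\in T(\mathbb K)$,
the fiber $\mathcal Y_\gamma$ has an irreducible family of $\mathbb K$-points of
height at most $c(\hgt(\gamma)+1)$ which, as sections over $\PP^1$, join two
general points of the total space.
\end{theorem}

\begin{proof}
In this proof, $c$ denotes constants depending only on $\mathcal Y\to T$. By
Noetherian induction we may replace $T$ by a dense open subset. So we may assume
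that $T$ is finite and \'etale over an open set $U\subset\PP^s$.

\emph{Step 1: there is a point of height at most $c\hgt(\gamma)$.}
This is clear if $\gamma$ is constant, so assume that it is not. Let
$\mathcal R\to U$ be the Weil restriction of $\mathcal Y$ along $T\to U$. It is
smooth and projective, and its fibers are products of fibers of $\mathcal Y$.
It comes with a $T$-morphism $\mathcal R\times_UT\to\mathcal Y$. Choose a smooth
projective compactification $\overline{\mathcal R}\to\PP^s$. It suffices to lift
every map $\PP^1\to\PP^s$ of degree $k\ge1$ to a map
$\PP^1\to\overline{\mathcal R}$ of degree at most $ck$.

The preimage of a general line is smooth. By \cite{GHS} and \cite[IV.6.10]{Kol},
it has a section $\rho$ over the line with ample normal bundle. The morphism
$\overline{\mathcal R}\to\PP^s$ is smooth along $\rho$, and its relative tangent
bundle is ample there. Compose $\rho$ with a self-map of $\PP^1$ of degree $k$.
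The relative tangent bundle remains ample, so
\[ \Mor(\PP^1,\overline{\mathcal R})\to\Mor_k(\PP^1,\PP^s) \]
is smooth at the composite. The target is irreducible. Hence a general map of
degree $k$ has a lift of degree $k\deg\rho$. An arbitrary map of degree $k$ is a
limit of general ones. The limit of the graphs of their lifts is an effective
cycle of degree one over $\PP^1$. Its horizontal component is a lift of degree
at most $k\deg\rho$.

\emph{Step 2: the normal bundle is not too negative.}
Choose a projective compactification $\overline{\mathcal Y}\to\overline T$, and
let $\mathcal W\to\PP^1$ be its pullback along $\gamma$. Step~1 gives a section
$\sigma$ of degree $k\le c\hgt(\gamma)$ in $\overline{\mathcal Y}$. Fix a
presentation
\[ \OO(-b)^{v}\to\OO(-a)^{u}\to
   \Omega_{\overline{\mathcal Y}/\overline T}\to0,\qquad a,b\ge0. \]
Write $\sigma^*\Omega_{\mathcal W/\PP^1}=\mathcal T\oplus\bigoplus_{i=1}^f
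\OO(g_i)$, with $\mathcal T$ torsion. Pulling back the presentation shows that
$g_i\ge-ak$ and $\mathrm{length}(\mathcal T)+\sum g_i\le ubk$. So the length of
$\mathcal T$ and all $g_i$ are at most $ck$.

If $\mathcal T$ is nonzero at $z\in\PP^1$, blow up the point $\sigma(z)$ and
lift $\sigma$. This lowers the length of $\mathcal T$, and when $\mathcal T=0$
the model is smooth along $\sigma$ \cite[3.3, Lemma 1 and Proposition 5]{BLR}.
The blowup divides the equations of $\sigma$ by a local parameter at $z$, so it
raises every $g_i$ by one. After at most $ck$ blowups, the model is smooth over
$\PP^1$ along $\sigma$, and the summands of the normal bundle $N_\sigma$ have
degree at least $-ck$. Only finitely many fibers have changed.

\emph{Step 3: attaching teeth.}
Through every point of $\mathcal Y$ there is a very free curve in the fiber
\cite[IV.3.9]{Kol}. Its degree can be bounded by a constant, since such curves
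deform to nearby points. If $f\ge2$, we take a triple cover and deform it,
keeping the point fixed. This gives an immersed very free curve with general
tangent direction at the point. If $f=1$, we use the fiber itself.

Attach such curves to $\sigma$ at general points, and let $\mathcal N$ be the
normal bundle of the resulting map from a comb. By \cite[Lemma 2.6]{GHS},
$\mathcal N|_\sigma$ is obtained from $N_\sigma$ by allowing a pole at each node
in the direction of the tooth. With $f(ck+1)$ teeth it can be made ample: this
is clear for directions along the summands, and hence true for general
directions. On the teeth, $\mathcal N$ is nef. Thus $\mathcal N$ is globally
generated, and $H^1(\mathcal N(-x-y))=0$ for general $x,y\in\sigma$. The comb
therefore smooths to a section with ample normal bundle and height at most
$c(k+1)$. Its deformations form the required family.
\end{proof}

\begin{corollary} \label{cor:hyp}
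Let $V\subset\PP^n\times\PP^1$, $n\ge2$, be an irreducible hypersurface of
bidegree $(d,e)$, whose general fiber over $\PP^1$ is irreducible and rationally
connected. Let $A$ be the hyperplane class of $\PP^n$. Then every resolution of
$V$ has a very free section $C$ with $A\cdot C\le c(n,d)\,(e+1)$.
\end{corollary}

\begin{proof}
Partition the space of integral hypersurfaces of degree $d$ in $\PP^n$ into
finitely many irreducible strata, over each of which there is a simultaneous
resolution. Rational connectedness is constant on each stratum
\cite[IV.3.11]{Kol}. The hypersurface $V$ is a $\mathbb K$-point of height $e$
of one stratum. Apply Theorem~\ref{thm:sec}, and take the strict transform of a
general member of the family that it provides.
\end{proof}

\section{The Upper Bound}

We first treat a fibration over the line. The idea is to replace it by a
hypersurface of bounded degree and of height linear in $h$, and then to control
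the boundary on this hypersurface. For bounded $h$, such fibrations are the
subject of \cite{Bir3}, and Steps 1--3 below use methods familiar from that work.
Step~4 is a variant of \cite[Lemma 3.2]{HMX}.

\begin{theorem} \label{thm:lift}
Let $W\to\PP^1$ be a contraction, with $W$ smooth and projective of dimension
$n\ge2$. Let $\Delta$ be $\epsilon$-small and big over $\PP^1$, and assume that
\[ K_W+\Delta\sim(h-2)F+E \]
with $h\ge0$ and $E$ negligible. Then $W$ has a very free section $C$ with
$\Delta\cdot C\le c(n,\epsilon)\,(h+1)$.
\end{theorem}

\begin{proof}
Now $c$ denotes constants depending only on $n$ and $\epsilon$.

\emph{Step 1: a model with an ample divisor.}
Let $Y_1$ be a minimal model over $\PP^1$. By Lemma~\ref{lem:neg},
$K_{Y_1}+\Delta_{Y_1}\sim(h-2)F$. Apply Theorem~\ref{thm:mmp} to
$(Y_1,(1+\tau)\Delta_{Y_1})$ for a small $\tau>0$, and let $Y$ be the relative
ample model. The birational map $W\dashrightarrow Y$ extracts no divisor, and
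$K_Y+\Delta_Y\sim(h-2)F$. The pair $(Y,\Delta_Y)$ is crepant to
$(Y_1,\Delta_{Y_1})$, so it is $\epsilon$-lc. Moreover, $-K_Y$ is $\QQ$-Cartier
and ample over $\PP^1$. Let $m,v,\eta$ be the constants of Theorem~\ref{thm:bab}
for its general fiber.

The pair $(Y,(1+\eta)\Delta_Y)$ is lc on a general fiber, so its non-lc locus
lies in finitely many fibers. The divisor
\[ K_Y+(1+\eta)\Delta_Y\sim-\eta K_Y+(1+\eta)(h-2)F \]
is ample over $\PP^1$. By Lemma~\ref{lem:cone}, it becomes nef after adding
$2nF$. Hence there is an integer $N$ with $h+1\le N\le c(h+1)$ such that
\[ P=-K_Y+NF \]
is ample.

\emph{Step 2: $P^n\le cN$.}
Suppose that $P-tF\sim D$ with $D$ effective. The pair
$(Y,(1-\eta)\Delta_Y+\eta D)$ is lc on a general fiber, and
\[ K_Y+(1-\eta)\Delta_Y+\eta D\sim\bigl((1-\eta)(h-2)+\eta(N-t)\bigr)F . \]
By Lemma~\ref{lem:cone}, the coefficient on the right is at least $-2n$. So
$t\le cN$. On the other hand, $P-tF$ is big whenever
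$0\le nt\,P^{n-1}\cdot F<P^n$, by Siu's inequality
\cite[Theorem 2.2.15]{Laz}. As $P^{n-1}\cdot F\le v$, the claim follows.

\emph{Step 3: a hypersurface model.}
Consider the integral divisor $D_0=mP+(N+1)F$. Since $D_0-F-K_Y=(m+1)P$ is
ample and $Y$ is klt, Kawamata--Viehweg vanishing gives $H^1(Y,D_0-F)=0$. Near a
general fiber, $D_0$ is Cartier, and its restriction to that fiber is very
ample. All sections of this restriction extend to $Y$.

Let $A$ be the free part of $|D_0|$ on a resolution of its base locus. Then $n+1$
general sections of $A$, together with the map to $\PP^1$, define a birational
morphism onto a hypersurface $V\subset\PP^n\times\PP^1$. Its bidegree $(d,e)$
satisfies
\[ d=A^{n-1}\cdot F\le c,\qquad e=A^n\le D_0^n\le cN . \]
Let $W_0\to V$ be a resolution that is an isomorphism over the smooth locus. By
Corollary~\ref{cor:hyp}, $W_0$ has a very free section $C$ with
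\begin{equation} \label{eq:AC}
A\cdot C\le cN,\qquad F\cdot C=1 .
\end{equation}
Let $p:W'\to W$ be a log resolution of $(W,\Delta)$ that dominates $Y$ and $W_0$,
and define $\Delta'$ as before Lemma~\ref{lem:small}. Replace $C$ by a general
deformation on $W_0$. Then $C$ lifts to a very free section of $W'$ which is
disjoint from all divisors that are exceptional over $W_0$.

\emph{Step 4: the boundary has small degree on $V$.}
Put $G=A+NF$. This is an ample Cartier divisor on $V$. We claim that
\begin{equation} \label{eq:deg}
\Delta'\cdot G^{n-1}\le cN .
\end{equation}
Let $W_1$ be a minimal model of $(W',\Delta')$ over the normalization of $V$. By
Lemma~\ref{lem:cone}, the divisor $Q=K_{W_1}+\Delta'_{W_1}+2nG$ is nef. On a
common resolution it differs from $K_{W'}+\Delta'+2nG$ by a divisor that is
exceptional over $V$. Adjunction on a general curve section gives
$(K_{W'}+(n-1)G)\cdot G^{n-1}\ge-2$, and so $(K_{W'}+2nG)\cdot G^{n-1}\ge0$.
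Therefore
\[ \Delta'\cdot G^{n-1}\le Q\cdot G^{n-1}\le(Q+G)^n
   =\mathrm{vol}\bigl(K_{W'}+\Delta'+(2n+1)G\bigr). \]
Pushing forward to $Y$ does not decrease the volume. Hence the right side is at
most the volume of $(h-2)F+(2n+1)(D_0+NF)$, which is at most $cN$ by Step~2.
This proves \eqref{eq:deg}.

\emph{Step 5: the boundary has small degree on $C$.}
The components of $\Delta'$ are of three kinds. Those that are exceptional over
$W_0$ do not meet $C$.

Next, consider those that are divisors on $W_0$ but exceptional over $V$. They
map into the singular locus of $V$. Their coefficients are less than $1$, so
their total contribution to $\Delta'$ is bounded by the pullback of one nonzero
partial derivative of the equation of $V$, of bidegree $(d-1,e)$. By
\eqref{eq:AC}, they contribute at most $cN$ to $\Delta'\cdot C$.

Finally, let $S'$ be a component that maps onto a divisor $S\subset V$. Put
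$a=A^{n-2}\cdot F\cdot S$ and $b=A^{n-1}\cdot S$. Projection from a general point
of $\PP^n$ is finite on $S$, and it pushes $S$ forward to a divisor of bidegree
$(a,b)$ in $\PP^{n-1}\times\PP^1$. The cone over this divisor contains $S$ but
not $V$. Its pullback to $W'$ contains $S'$, so
\[ S'\cdot C\le a\,A\cdot C+b\le c\bigl((n-1)Na+b\bigr)
   =c\,G^{n-1}\cdot S\le c\,G^{n-1}\cdot S' . \]
By \eqref{eq:deg}, these components also contribute at most $cN$.

Thus $\Delta'\cdot C\le cN$. As $E$ is effective,
$p^*(K_W+\Delta)\cdot C\ge h-2\ge-2$. Lemma~\ref{lem:small} now gives
$p^*\Delta\cdot C\le cN$. The image of $C$ in $W$ is the required section.
\end{proof}

We can now go through the adjoint chain by induction.

\begin{theorem} \label{thm:ind}
Let $X$ be a smooth projective rationally connected variety of dimension
$n\ge1$. Let $\Delta$ be big and $\epsilon$-small, with $K_X+\Delta$
pseudo-effective. Then there are a very free curve $C$ and a quotient sum
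$\Theta$ such that $K_X+\Delta+\Theta$ is pseudo-effective and
\[ \Delta\cdot C\le c(n,\epsilon)\,\bigl(1+w(\Theta)\bigr). \]
\end{theorem}

\begin{proof}
We use induction on $n$, for all $\epsilon$ at once. Let $\theta$ be the least
number for which $K_X+\theta\Delta$ is pseudo-effective. It is rational, and
$0<\theta\le1$. If $C$ and $\Theta$ work for $\theta\Delta$, then $C$ and
$(\frac1\theta-1)K_X+\frac1\theta\Theta$ work for $\Delta$. So we may assume that
$\theta=1$. Then $K_X+\Delta$ is not big, and we use the notation of
Lemma~\ref{lem:step}.

\emph{A curve in the base.}
If $Z$ is a point, let $\beta:\PP^1\to Z$ be constant, and put $h=0$ and
$\Theta=0$.

Otherwise, write $L\sim A_Z+D_Z$ with $A_Z$ ample and $D_Z$ effective. For a
small rational $\tau\in(0,1)$, take a general effective $G_Z\sim M+\tau A_Z$
with small coefficients. Then
\[ \Delta_Z=B+G_Z+\tau D_Z\sim B+M+\tau L \]
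is big and $(\delta/2)$-small, and $K_Z+\Delta_Z\sim(1+\tau)L$. The variety $Z$
is rationally connected. By induction, it carries a very free curve $\beta$ and
a quotient sum $\Theta_Z$ such that $(1+\tau)L+\Theta_Z$ is pseudo-effective and
$\Delta_Z\cdot\beta\le c(1+w(\Theta_Z))$. Put
\[ h=(L-K_Z)\cdot\beta=(B+M)\cdot\beta . \]
Then $0\le h\le\Delta_Z\cdot\beta$.

Compose the maps occurring in $\Theta_Z$ with $X\dashrightarrow Z$, and divide
the coefficients by $1+\tau$. This defines a quotient sum $\Theta$ on $X$ with
$w(\Theta)\ge w(\Theta_Z)/2$. By \eqref{eq:pull}, the class $p_*\pi^*L+\Theta$ is
pseudo-effective. Since $K_X+\Delta\sim p_*\pi^*L+p_*E$ with $p_*E$ effective,
$K_X+\Delta+\Theta$ is pseudo-effective too. In both cases,
\[ h+1\le c\bigl(1+w(\Theta)\bigr). \]

\emph{Lifting the curve.}
Replace $\beta$ by a general deformation. Then it lies in the open set $Z^\circ$
for $E$, and it is transversal to $\pi$ and to the restrictions of $\pi$ to all
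strata of $\Delta'$. The fiber product $W=X'\times_Z\PP^1$ is smooth, of
dimension between $2$ and $n+1$, and $W\to\PP^1$ is a contraction. The pullback
$\Delta_W$ of $\Delta'$ has snc support and coefficients at most $1-\epsilon$,
and it is big over $\PP^1$. The pullback $E_W$ of $E$ is negligible. Since
$K_{W/\PP^1}$ is the pullback of $K_{X'/Z}$, we have
\[ K_W+\Delta_W\sim(h-2)F+E_W . \]
Theorem~\ref{thm:lift} gives a very free section $C$ of $W$ with
$\Delta'\cdot C\le c(h+1)$. By transversality, there is an exact sequence
\[ 0\to T_W|_C\to T_{X'}|_C\oplus T_{\PP^1}\to\beta^*T_Z\to0 . \]
The outer terms are ample or zero, so $C$ is very free on $X'$. After a general
deformation, its image in $X$ is very free. As $K_X+\Delta$ is pseudo-effective,
Lemma~\ref{lem:small} gives
$\epsilon\,p^*\Delta\cdot C\le\Delta'\cdot C\le c(1+w(\Theta))$.
\end{proof}

\begin{theorem} \label{thm:main}
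For every $n\ge1$ there is a constant $c_n$ with the following property. If $X$
is a complex projective variety of dimension $n$ and $H$ is a nef and big
$\QQ$-Cartier divisor on $X$, then
\[ (n+1)\level(H)+\keel(H)\ \le\ \cdeg(H)\ \le\
   c_n\,\bigl(\level(H)+\keel(H)\bigr). \]
\end{theorem}

\begin{proof}
We may assume that $X$ is smooth. By Theorem~\ref{thm:lb}, it remains to prove
the upper bound when $X$ is rationally connected, and then $\ell=\level(H)$ is
finite. By Kodaira's lemma, a nef and big divisor is the sum of an ample divisor
and an arbitrarily small multiple of a fixed effective divisor. So every positive
rational multiple of $H$ is equivalent to a $\frac12$-small divisor. By
Theorem~\ref{thm:mmp}, $\ell$ is rational.

Apply Theorem~\ref{thm:ind} to a $\frac12$-small $\Delta\sim H/\ell$. Then
$H+\ell K_X+\ell\Theta$ is pseudo-effective, so $\ell\,w(\Theta)\le\keel(H)$.
Hence $H\cdot C\le c(n,\frac12)\,(\ell+\keel(H))$.
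\end{proof}

\begin{remark}
The quotient sum constructed in this proof involves only the successive bases of
the adjoint chain, of which at most $n-1$ have positive dimension. These maps
alone therefore determine the connecting degree up to a factor depending on $n$.
\end{remark}

\begin{remark}
The constant $c_n$ must grow fast. Let $X$ be a terminal weighted projective
space and $H=-K_X$. The level is $1$. The keel is $0$, because the smooth locus
contains a very free curve. Since $H^n\le\cdeg(H)^n$ (see \cite[V.2]{Kol}), the
examples in \cite{Kas} show that $c_n$ is at least doubly exponential in $n$.
\end{remark}

We close with the consequences announced in the introduction.

\begin{corollary} \label{cor:forms}
Let $X$ be smooth and projective, and let $H$ be nef and big. Let $\lambda$ be
the supremum of the ratios $p/q$ such that $qH$ is integral and
$H^0(X,\Omega_X^{\otimes p}(qH))\ne0$. Then
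\[ \lambda\le\cdeg(H)\le4c_n\lambda . \]
\end{corollary}

\begin{proof}
A nonzero section restricts to a nonzero section on a general deformation of any
very free curve $C$. The summands of $\Omega_X|_C$ have degree at most $-1$, so
$p\le q\,H\cdot C$.

Conversely, suppose that $H+\sum t_iK_{\pi_i}$ is pseudo-effective, where we
allow the identity among the maps $\pi_i:X\dashrightarrow Z_i$. Then
$2H+\sum t'_iK_{\pi_i}$ is big for rational $t'_i\ge0$ close to $t_i$. Each
$K_{\pi_i}$ embeds in $\Omega_X^{\otimes\dim Z_i}$, so
$\lambda\ge\frac12\sum t_i\dim Z_i$. Hence $4\lambda\ge\level(H)+\keel(H)$.
\end{proof}

\begin{corollary} \label{cor:slope}
Let $X$ and $H$ be as above, and let $\alpha$ be a movable curve class. If every
nonzero torsion-free quotient of $T_X$ has $\alpha$-slope at least $\mu>0$, then
\[ \cdeg(H)\le 2c_n\,\frac{H\cdot\alpha}{\mu} . \]
\end{corollary}

\begin{proof}
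For $\pi:X\dashrightarrow Z$, the class $-K_\pi$ is the determinant of a
torsion-free quotient of $T_X$ of rank $\dim Z$. So
$-K_\pi\cdot\alpha\ge\mu\dim Z$. Intersecting the classes in the definitions of
level and keel with $\alpha$ gives
$H\cdot\alpha\ge\frac\mu2(\level(H)+\keel(H))$.
\end{proof}

\begin{corollary} \label{cor:fano}
Let $X$ be a klt Fano variety of dimension $n$ whose tangent sheaf is semistable
with respect to $-K_X$. By \cite{DGP}, this holds if $X$ is K\"ahler--Einstein.
Then two general points of $X$ lie on an irreducible rational curve of
anticanonical degree at most $2n\,c_n$.
\end{corollary}

\begin{proof}
Let $H$ be the pullback of $-K_X$ to a resolution. Apply
Corollary~\ref{cor:slope} with $\alpha=H^{n-1}$ and $\mu=H^n/n$.
\end{proof}

\end{document}
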